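\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\adeg}[1]{\lvert\deg(#1)\rvert}

\begin{document}

\title[Exotic embeddings of every surface]{Exotic embeddings of every closed surface in the $4$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every closed connected surface, with every possible normal Euler number, has infinitely many smooth embeddings in $S^4$ that are topologically isotopic and have pairwise non-diffeomorphic complements. The case of $\R P^2$ is a theorem of Miyazawa. We distinguish the embeddings by the Real Seiberg--Witten degree of branched covers, which in general are not cyclic.
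\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Surfaces in $4$-manifolds are closed, connected and smoothly embedded unless we say otherwise. The sphere $S^4$ always has its standard smooth structure.

\subsection{Exotic surfaces in $S^4$}
Two surfaces form an \emph{exotic pair} if they are topologically but not smoothly isotopic. They then have the same homeomorphism type and the same normal Euler number $e$. In $S^4$, an orientable surface has $e=0$. By the Whitney--Massey theorem \cite{Mas}, the values that occur for $\#_h\R P^2$ are $e=-2h,-2h+4,\dots,2h$. We call these values of $e$ \emph{admissible}, and ask which types of surface occur in exotic pairs.

Finashin--Kreck--Viro \cite{FKV} found exotic surfaces with $h=10$. The genus was lowered to $6$ by Finashin \cite{Fin} and to $5$ by Mati\'c--\"Ozt\"urk--Reyes--Stipsicz--Urz\'ua \cite{MORSU}. Miyazawa \cite[Theorems 1.1 and 1.2]{Miy} gave infinitely many topologically isotopic projective planes with pairwise non-diffeomorphic exteriors, and his method applies whenever $|e|=2h$. Further exotic projective planes are due to Kuhrman \cite{Kuh} and Bohm--Montague \cite{BM}. All these examples have $e\ne0$. The existence of exotic orientable surfaces in $S^4$ is recorded as an open question by Conway--Galvin \cite{CG}.

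We extend Miyazawa's existence theorem to all types.

\begin{theorem}\label{main}
For every closed connected surface and every admissible $e$, there are infinitely many smooth embeddings of the surface in $S^4$ with normal Euler number $e$ which are topologically isotopic and whose complements are pairwise non-diffeomorphic.
\end{theorem}

In particular, there are exotic orientable surfaces of every genus $g\ge 0$, and exotic non-orientable surfaces with $e=0$ of every even genus.

\begin{remark}
A stronger statement would be that every \emph{unknotted} surface has infinitely many exotic copies. We do not prove this. Our examples are topologically unknotted when $|e|=2h$. In the other cases their groups are not cyclic, and the proof depends on that.
\end{remark}

\subsection{Background and ingredients}
The invariant we use is the degree of the Real Bauer--Furuta map, introduced in \cite{Miy} and studied for general involutions by Baraglia \cite{Bar}. Miyazawa multiplies the degree by $3$ by summing with a $2$-knot whose group becomes cyclic when the square of the meridian is killed. We use a satellite operation along a loop of order four instead. The behaviour of the degree under satellite operations was studied in \cite{BM}. Our companion is the following $2$-knot.

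\begin{theorem}\label{knot}
There is a $2$-knot $S\subset S^4$, with meridian $z$, such that $\adeg{S}=3$ and $\pi_1(S^4\setminus S)/\langle\!\langle z^4\rangle\!\rangle\cong\Z/4$.
\end{theorem}

We also need a non-zero degree to multiply. For a torus, or a Klein bottle with $e=0$, the degree of the double branched cover vanishes for parity reasons. We therefore use a larger cover. Let $\Omega$ be the set of two-element subsets of $\{1,\dots,5\}$. The symmetric group $\mathfrak S_5$ acts on $\Omega\times\{\pm1\}$, through the sign on the second factor. Let $\iota$ be the involution that changes the second coordinate.

\begin{theorem}\label{blocks}
There are a Klein bottle $G_1\subset S^4$ and a torus $G_2\subset S^4$, both with $e=0$, and surjections $\Phi\colon\pi_1(S^4\setminus G_j)\to\mathfrak S_5$ taking meridians to transpositions, with the following property. The branched cover $X$ associated with $\Omega\times\{\pm1\}$ has $b_1=0$, $\chi=40$ and $\sigma=0$, and it has a symplectic form which $\iota$ reverses.
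\end{theorem}

We build $G_j$ by equivariant Luttinger surgery on a surface bundle, in the manner of the reverse engineering of Fintushel--Park--Stern \cite{FPS}. Equivariant torus surgeries on a product of genus two surfaces are used in \cite{Asph} to construct surfaces in $S^4$ with aspherical complements. A genus two bundle over a punctured torus, with a monodromy that exchanges the handles and with two Luttinger surgeries, appears in work of Lidman--Piccirillo \cite{LiP}.

\subsection{Organization of this paper}
Section~\ref{sec:degree} collects the properties of the degree. In Section~\ref{sec:satellite} we prove Theorem~\ref{knot} and derive a criterion for a surface to have infinitely many exotic copies. Theorems~\ref{blocks} and~\ref{main} are proved in Section~\ref{sec:examples}.

\section{Involutions and the degree}\label{sec:degree}

\subsection{Definition}
A \emph{Real $4$-manifold} is a closed connected oriented $4$-manifold $X$ with an orientation preserving involution $\iota$ whose fixed set is empty or two-dimensional. We write $b_{1,-}$ and $b^+_-$ for the dimensions of the $(-1)$-eigenspaces of $\iota^*$ in $H^1(X;\R)$ and $H^+(X)$. A \emph{Real spin$^c$ structure} $\s$ is a spin$^c$ structure with an anti-linear involution $I$ of its spinor bundle that covers $\iota$ and is compatible with Clifford multiplication. A spin structure to which $\iota$ lifts with order four determines one, called a \emph{Real spin structure}.

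Suppose that $b_{1,-}=0$, and put $d(\s)=(c_1(\s)^2-\sigma(X))/8$. The \emph{framed moduli space} is the space of $I$-invariant solutions of the Seiberg--Witten equations modulo the identity component of the $I$-invariant gauge group. Its virtual dimension is $d(\s)-b^+_-$. When this is zero, $\adeg{X,\s}$ is the absolute value of its signed count, reducible included. Equivalently, it is the absolute value of the mapping degree of the Real Bauer--Furuta map \cite[Section 3.3]{Miy}. In other dimensions we set $\adeg{X,\s}=0$.

For a $2$-knot $K$, the number $\adeg{K}$ is the degree of the Real spin structure on the double branched cover $\Sigma_2(K)$. It is multiplicative under connected sum and equals $1$ for the unknot \cite[Propositions 3.6 and 3.14]{Miy}. If $\Sigma_2(K)$ is an integral homology sphere, it has no other Real spin$^c$ structure \cite[Lemma 3.2]{Miy}.

\subsection{Gluing}
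A \emph{neck} in $X$ is an invariant hypersurface, identified equivariantly with one of the following:
\begin{enumerate}
\item[(a)] $S^3$ with the rotation by $\pi$ about a great circle;
\item[(b)] $S^1\times S^2$ with the rotation by $\pi$ of the first factor.
\end{enumerate}
A \emph{cap} is $B^4$ in case (a), and either $S^1\times B^3$ or $D^2\times S^2$ in case (b), with the evident rotation.

\begin{proposition}\label{gluing}
Cut $X$ along finitely many disjoint necks and cap all the boundary components. Let $X_1,\dots,X_k$ be the components of the result. Then $b_{1,-}(X)=\sum b_{1,-}(X_i)$. A Real spin$^c$ structure $\s$ on $X$ induces Real spin$^c$ structures $\s_i$ on the $X_i$, and every collection $(\s_i)$ arises in this way. If $b_{1,-}(X)=0$, then
\[
\adeg{X,\s}=\prod_i\adeg{X_i,\s_i}.
\]
\end{proposition}

For one separating neck this follows from \cite[Theorem 2.12]{Miy}. We also need non-separating necks, so we give the argument.

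\begin{proof}
The involution preserves the two sides of each neck, so each $X_i$ is a Real $4$-manifold. It acts trivially on the real cohomology of necks and caps, and the first assertion follows from the Mayer--Vietoris sequence.

Real line bundles on a neck are classified by its second equivariant cohomology with coefficients in $\Z$ twisted by the sign. This group vanishes in both cases. Hence each neck has only one Real spin$^c$ structure, and it extends over the caps. This gives the second assertion.

Choose an invariant metric that is a long product near each neck, with the standard metric of positive scalar curvature on the cross-section. No non-zero constant function on a neck, or on a component of the cut manifold, is anti-invariant. So the identity component of the $I$-invariant gauge group acts freely, even on reducible configurations. Since $b_{1,-}=0$, the quotients are contractible Hilbert manifolds.

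On a neck, the Chern--Simons--Dirac functional is single valued on this quotient. By the Weitzenb\"ock formula it has exactly one critical point, the reducible, and that point is non-degenerate. Thus every finite energy trajectory on the cylinder is constant.

Attach cylindrical ends to the components of the cut manifold, and take a generic perturbation supported away from the ends. There are no broken trajectories, so the finite energy framed moduli spaces are compact manifolds. The usual gluing theorem at a non-degenerate critical point with trivial stabilizer \cite[Sections 19 and 24]{KM} identifies their product with the framed moduli space of $X$ when the necks are long. The determinant lines are trivial and are compatible with gluing, so this identification preserves orientations up to an overall sign. Therefore $\adeg{X,\s}$ is the product of the absolute values of the counts on the pieces, where a piece of non-zero virtual dimension counts as zero.

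The same formula holds for each $X_i$, with an extra factor for each cap. Apply it also to the decompositions $B^4\cup B^4$ and $S^1\times B^3\cup D^2\times S^2$ of the double branched cover of the unknot. That manifold has degree $1$, so every cap contributes the factor $1$.
\end{proof}

\subsection{Non-vanishing}
Part (2) of the next lemma is a special case of Baraglia's localisation formula \cite{Bar}. We write $SW$ for the ordinary Seiberg--Witten invariant.

\begin{lemma}\label{parity}
Let $\s$ be a Real spin$^c$ structure on $X$, and let $d=d(\s)$.
\begin{enumerate}
\item If $b_{1,-}=b^+_-=d=0$, then $\adeg{X,\s}$ is odd.
\item Suppose that $b_1=0$, $b^+=2d-1$ and $b^+_-=d$, with $d$ even. If $SW(X,\s)$ is odd, then $\adeg{X,\s}\equiv2 \pmod 4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Real Bauer--Furuta map commutes with the gauge transformation $-1$, and it is a linear isomorphism on the fixed subspaces. Its degree is therefore odd.

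(2) Take a finite dimensional approximation of the ordinary monopole map that is equivariant for $S^1$ and $I$:
\[
\psi\colon\C^{k+d}\oplus W\longrightarrow\C^k\oplus W\oplus H^+(X).
\]
Let $\eta\in H^+(X)$ be small, non-zero and $I$-invariant. The solutions of $\psi=\eta$ in a large ball are irreducible. Modulo $S^1$ they form the compact zero set of an $I$-equivariant section of a vector bundle, whose Euler number is $\pm SW(X,\s)$ \cite{BF}. Each $S^1$-orbit preserved by $I$ contains exactly two points fixed by $I$.

The section has index zero. So does its restriction to the fixed locus of $I$, because $d=b^+_-$. We perturb it equivariantly in three stages. First make it transverse on the fixed locus. At each of the finitely many zeros there, the normal derivative is a map between spaces of equal dimension, so we can next make it invertible. Finally make the section transverse where $I$ acts freely.

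The free zeros come in pairs, so the number of fixed zeros is odd. Each fixed zero gives two Real solutions, exchanged by $-1$. Their signs differ by $(-1)^d=1$.
\end{proof}

We will also use the following known fact; see Sung \cite{Sun}.

\begin{lemma}\label{circle}
Let $X$ be a closed oriented $4$-manifold with $b_1=0$ and $b^+>1$. Let $R$ be a compact oriented $4$-manifold with the rational homology of a circle and with $\partial R=S^1\times S^2$. Assume that $H^1(R;\Z)\to H^1(\partial R;\Z)$ is an isomorphism. Form $X'$ by replacing a neighbourhood of a circle in $X$ by $R$. If $\s'$ agrees with $\s$ outside $R$, then $SW(X',\s')=\pm SW(X,\s)$.
\end{lemma}

Indeed, $X'$ results from $X\#(R\cup S^1\times B^3)$ by surgery on a generator of $H_1$ modulo torsion. The lemma thus combines the connected sum formula \cite{Bau} with the formula for surgery on a loop.

\section{A satellite construction}\label{sec:satellite}

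We write $E(K)$ for the exterior of a $2$-knot $K$, and $\widehat E(K)=E(K)\cup S^1\times B^3$ for the result of surgery on $K$. Let $F\subset S^4$ be a surface and $q$ a circle in its complement. Identify the exterior $D^2\times S^2$ of $q$ with a tubular neighbourhood of $K$. The image of $F$ is the \emph{satellite} $F(q,K)\subset S^4$. It has the same type and normal Euler number as $F$. Its complement is obtained from that of $F$ by replacing a neighbourhood of $q$ by $E(K)$, with the meridian of $K$ parallel to $q$.

\subsection{Construction of the companion}

\begin{proof}[Proof of Theorem~\ref{knot}]
Let $U$ be the closure of the $3$-braid $\sigma_1\sigma_2^{-1}$, which is an unknot, and let $A$ be its axis. Let $m$ be a meridian of $U$, and let $\mu,\lambda$ be the meridian and longitude of $A$. The link group is the semidirect product of the free group $\langle x_1,x_2,x_3\rangle$ with $\langle\mu\rangle$, where $\mu$ acts by
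\[
x_1\mapsto x_1x_2x_1^{-1},\qquad x_2\mapsto x_3,\qquad x_3\mapsto x_3^{-1}x_1x_3 .
\]
Hence it is generated by $m=x_2$ and $\mu$. In homology, $\lambda=3m$. For one sign $\epsilon$, filling $A$ along $\mu+2\epsilon\lambda$ turns $U$ into the closure of $\sigma_1\sigma_2^{-1}(\sigma_1\sigma_2)^6$. This is the $(-2,3,7)$-pretzel knot.

Let $W$ be the product of the link exterior with a circle $s$, and put $z=\lambda+s$. Fill the boundary component of $W$ at $U$ with $T^2\times D^2$ so as to kill $s+2m$. We fill the component at $A$ in three ways:
\[
\begin{array}{c|ccc}
\text{result}&W_0&W_1&W_2\\ \hline
\text{curve killed}&\mu&\mu+2\epsilon\lambda&\mu+2\epsilon z
\end{array}
\]
In each case $H_1(W_i)\cong\Z$ is generated by $z=m$. We have $W_0\cong S^1\times S^3$, because $U$ is unknotted. The manifold $W_1$ is $\widehat E(K)$, where $K$ is the $2$-twist spin of the pretzel knot. By \cite[Theorem 4.32]{Miy}, $\adeg{K}=3$.

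\underline{Step 1: $W_2$ is surgery on a $2$-knot in $S^4$.}
In $W_0$ and in $W_2$, push $z$ into the copy of $T^2\times D^2$ at $A$, and do surgery on it with the product framing. This turns $T^2\times D^2$ into a Montesinos twin, that is, a neighbourhood of two spheres meeting in two points. The meridians of the spheres are $(z,\mu)$ for $W_0$ and $(z,\mu+2\epsilon z)$ for $W_2$.

A diffeomorphism of the boundary of the twin extends over the twin if it preserves the lattice spanned by the two meridians and acts on it by a matrix whose entries have even sum \cite{Mon}. Thus the two surgered manifolds are diffeomorphic. The first is surgery on a generator of $\pi_1(S^1\times S^3)$, so it is $S^4$. Hence $W_2=\widehat E(S)$ for a $2$-knot $S\subset S^4$ with meridian $z$.

\underline{Step 2: the group.}
Let $\Pi=\pi_1(W_2)/\langle\!\langle z^4\rangle\!\rangle$. In $\Pi$, the element $s=m^{-2}$ is central and $\mu^2=z^{-4\epsilon}=1$. So $\Pi/\langle s\rangle$ is generated by two elements of order at most two. Its abelianization is $\Z/2$, and $\mu$ maps to zero there. It is therefore dihedral of order twice an odd number, and $\mu$ lies in the subgroup of odd order. Thus $\mu\in\langle s\rangle$. It follows that $\Pi$ is generated by $m$, so $\Pi\cong\Z/4$.

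\underline{Step 3: the degree.}
By Proposition~\ref{gluing}, $\adeg{K}$ and $\adeg{S}$ are the degrees of the Real spin structures on the double covers of $W_1$ and $W_2$; compare \cite[Proposition 7.3]{MPT}. The two covers agree over $W$. Over the boundary component at $A$ lies a $3$-torus, with homology basis $\mu,s,2\lambda$, on which $\iota$ is a translation.

The two fillings differ by the linear map that fixes $\lambda$ and $s$ and sends $\mu$ to $\mu+2\epsilon s$. Its lift commutes with $\iota$ and is the identity modulo $2$, so it preserves every spin structure. The two double covers are therefore unions of the same two Real spin manifolds along $T^3$. The Real Floer homotopy type of this torus is $S^0$ \cite[Proposition 4.24]{Miy}. By \cite[Corollary 2.14]{Miy}, both degrees are, up to sign, the product of the same two relative degrees. Hence $\adeg{S}=3$.
\end{proof}

Let $nS$ be the connected sum of $n$ copies of $S$. Killing the fourth power of its meridian again gives $\Z/4$. Its $2$-fold and $4$-fold cyclic branched covers are thus simply connected with Euler characteristic $2$, so they are homotopy spheres. Also $\adeg{nS}=3^n$.

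\subsection{Topological isotopy}

\begin{lemma}\label{top}
Let $F\subset S^4$ be a surface. Let $V\subset S^4\setminus F$ be a compact connected submanifold of codimension zero whose fundamental group is $\Z/2$ or the quaternion group $Q_8$. For every circle $q$ in the interior of $V$, the surfaces $F(q,nS)$ and $F$ are topologically isotopic.
\end{lemma}

\begin{proof}
Form $V_n$ from $V$ by replacing a neighbourhood of $q$ by $E(nS)$. There is a homology equivalence $\psi\colon E(nS)\to S^1\times B^3$ that is the identity on the boundary. Extend it by the identity to $\Psi\colon V_n\to V$.

Since $q^4=1$, van Kampen's theorem shows that $\Psi$ is an isomorphism on $\pi_1$. In the universal cover, each component over $E(nS)$ is a cyclic cover of degree $1$, $2$ or $4$, and so is a homology circle. Hence $\Psi$ is a homotopy equivalence.

As a homology equivalence, $\psi$ underlies a degree one normal map relative to the boundary. Its topological normal invariant lies in
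\[
[S^1\times B^3/\partial,\,G/TOP]=\pi_3(G/TOP)\oplus\pi_4(G/TOP)=\Z .
\]
This group is detected by the signature, so $\psi$ is normally bordant to the identity. Extend such a bordism by a product to a normal bordism from $\Psi$ to the identity of $V$.

The quadratic kernel complex \cite{Ran} of the extended bordism is induced from that of the original one along
\[
\Z[\Z]\to\Z[\Z/4]\to\Z[\pi_1V].
\]
It is already a Poincar\'e complex over $\Z[\Z/4]$, because $\psi$ is a homology equivalence with these coefficients. The surgery obstruction therefore lies in the image of $L^h_5(\Z[\Z/4])$, and this group is zero \cite{HT}. So $V_n$ and $V$ are $h$-cobordant relative to the boundary.

The Whitehead groups of $\Z/2$ and $Q_8$ vanish. The topological $s$-cobordism theorem for finite groups \cite{FQ} now gives a homeomorphism $V_n\to V$ that is the identity on the boundary. Extending it by the identity gives an orientation preserving homeomorphism of $S^4$ carrying $F(q,nS)$ to $F$. Every such homeomorphism is isotopic to the identity \cite{FQ}.
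\end{proof}

\subsection{A criterion for exoticness}
A \emph{Real cover} of $F$ is a finite transitive $\pi_1(S^4\setminus F)$-set with a free involution $\iota$ that commutes with the action. The associated branched cover of $S^4$ carries an involution, and in all our examples it is a Real $4$-manifold. An \emph{equivariant surgery} on a Real $4$-manifold is surgery on a pair of disjoint framed circles exchanged by $\iota$.

\begin{proposition}\label{criterion}
Let $F,V,q$ be as in Lemma~\ref{top}, and put $F_n=F(q,nS)$. Fix a Real cover of $F$ and transport it to $F_n$ by the homeomorphism above. Let $X_n$ be the resulting branched cover. Suppose that:
\begin{enumerate}
\item the loop $q$ has an orbit consisting of two sheets exchanged by $\iota$;
\item for every $n$, finitely many equivariant surgeries turn $X_n$ into a Real $4$-manifold $X_n'$ with $b_{1,-}=0$ that has a Real spin$^c$ structure of non-zero degree.
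\end{enumerate}
Then the complements $S^4\setminus F_n$ have infinitely many diffeomorphism types.
\end{proposition}

\begin{proof}
Suppose not. A finitely generated group has finitely many actions on a set of given finite size. Hence there are an integer $n$ and infinitely many $k$ for which some orientation preserving diffeomorphism $S^4\setminus F_k\to S^4\setminus F_n$ lifts equivariantly to the covers. Fix such a $k$. We use this lift to regard the cover $Y$ of $S^4\setminus F_k$ as the complement of the preimage of $F_n$ in $X_n$.

The image of $\pi_1(E(kS))$ in $\pi_1(S^4\setminus F_k)$ is generated by $q$. By (1), $Y/\iota$ therefore contains a copy $R$ of $E(kS)$ whose preimage $\widetilde R\subset Y$ is its connected double cover. Coverings are injective on $\pi_1$, so $\pi_1(R)$ and $\pi_1(\partial R)$ have the same image in $\pi_1(Y/\iota)$. Thus every loop in $Y/\iota$ can be homotoped off $R$.

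The surgery circles in (2) lie in $Y$ by general position, and homotopy implies isotopy for circles in a $4$-manifold. So we may move them equivariantly off $\widetilde R$. Then $\widetilde R$ embeds equivariantly in $X_n'$, and its boundary is a neck. Capping $\widetilde R$ with $D^2\times S^2$ gives $\Sigma_2(kS)$, whose only Real spin$^c$ structure has degree $3^k$. By Proposition~\ref{gluing}, every degree of $X_n'$ is divisible by $3^k$. Since $k$ is arbitrarily large, this contradicts (2).
\end{proof}

\section{Examples and calculations}\label{sec:examples}

\subsection{A Klein bottle and a torus}
Fix $j\in\{1,2\}$. In this subsection we prove Theorem~\ref{blocks}.

\subsubsection{Construction}
Put $\alpha=(1-i)/2$ and $\beta=i$. Let $T$ be the torus $\C/(\Z\alpha+\Z\beta)$ with a small round disc about $0$ removed. Complex conjugation $r_1$ acts on $T$ and fixes a single arc.

Choose an area preserving diffeomorphism of $T$ that commutes with $-1$, is the identity near $\partial T$, and acts on homology by $\alpha\mapsto\beta$, $\beta\mapsto-\alpha$. A product of symmetric Dehn twists will do. Let $r_2$ be the conjugate of $r_1$ by this diffeomorphism. On homology,
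\begin{equation}\label{reflections}
r_1\alpha=\alpha+\beta,\quad r_1\beta=-\beta,\qquad r_2\alpha=-\alpha,\quad r_2\beta=\beta-\alpha .
\end{equation}
In particular $r_1r_2$ has trace $-3$.

Form a genus two surface $\Sigma=T_1\cup C\cup T_2$ from two copies of $T$ and the annulus $C=\R/2\pi\Z\times[-1,1]$, with coordinates $(\theta,u)$. Attach $T_1$ at $u=-1$, where $\theta$ is the argument. Attach $T_2$ at $u=1$, where $-\theta$ is the argument. We write $\alpha_i,\beta_i$ for the basis curves in $T_i$.

Choose a function $p(u)$ equal to $\pi$ near $-1$ and satisfying $p(u)+p(-u)=\pi$. Define four diffeomorphisms of $\Sigma$:
\[
\begin{array}{c|ccc}
 &\text{on }T_1&\text{on }C&\text{on }T_2\\ \hline
\kappa&-1&(\theta+\pi,u)&-1\\
f&-1&(\theta+p(u),u)&\mathrm{id}\\
g&\mathrm{id}\colon T_1\to T_2&(-\theta,-u)&\mathrm{id}\colon T_2\to T_1\\
r&r_1&(-\theta,u)&r_2
\end{array}
\]
The flat area forms on the three pieces glue, in action-angle coordinates, to a form $\omega_\Sigma$. It is preserved by $\kappa,f,g$ and reversed by $r$. The maps $\kappa,g,r$ are involutions, $\kappa$ commutes with the other three maps, and $gfg^{-1}=\kappa f$.

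Let $B$ be a once-punctured torus, with curves $a,b$ meeting once at the base point. Regard $B$ as a hyperbolic orbifold with mirror boundary. Its orbifold group is
\[
\Gamma=\langle a,b,\rho\mid \rho^2,\ [\rho,[a,b]]\rangle .
\]
It acts on $\Sigma$ by $a\mapsto f^j$, $b\mapsto g$, $\rho\mapsto r$. Put
\[
M_0=(\mathbb H^2\times\Sigma)/\Gamma .
\]
This is a closed oriented $4$-manifold. The image of the fixed points is a surface $G_j\subset M_0$, the mapping torus of $\kappa^j$ on the fixed circle of $r$. Since $\kappa$ reverses that circle, $G_1$ is a Klein bottle and $G_2$ is a torus.

The orientation preserving subgroup of $\Gamma$ defines a double cover of $M_0$ branched along $G_j$. It is a $\Sigma$-bundle over the double $DB$ of $B$. It has $\chi=4$, and $\sigma=0$ because the fibre has genus two. The product form $\omega_{\mathbb H^2}+\omega_\Sigma$ descends to it and is reversed by the covering involution. The fixed surface is Lagrangian and has Euler characteristic zero, so $G_j$ has normal Euler number zero.

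Choose an arc in $T_1$ parallel to $\alpha_1$ with its ends at $\theta=\pm\pi/2$. Together with its image under $g$ and the segments $\theta=\pm\pi/2$ of $C$, it forms a simple closed curve $\delta$. The map $g$ rotates $\delta$ by a half turn. We arrange that $\delta$ misses each $\alpha_i$ and meets each $\beta_i$ once.

Let $L_1\subset M_0$ be the torus swept out by $\alpha_2$ over $a$, and let $L_2$ be the torus swept out by $\delta$ over $b$. They are disjoint from each other and from $G_j$, and their lifts are Lagrangian. Let $\lambda_1\subset L_1$ be the loop swept out by one point of $\alpha_2$. Let $b'\subset L_2$ be the loop that follows the half of $\delta$ through $T_1$ and then runs over $b$. Put $\lambda_2=b'+2\delta$.

Let $\mu_i$ be the meridian of $L_i$, and push $\lambda_i$ off with the Lagrangian framing. Define $M$ by the torus surgeries on $L_1$ and $L_2$ that kill $\mu_1+\lambda_1$ and $\mu_2+\lambda_2$. In the double cover these are Luttinger surgeries \cite{ADK}. We perform them over $B$ and transport them to the other half by the involution. So the double cover of $M$ branched along $G_j$ has $\chi=4$ and $\sigma=0$, and has a symplectic form which the involution reverses.

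\subsubsection{The ambient manifold}

\begin{proposition}\label{standard}
The manifold $M$ is diffeomorphic to $S^4$.
\end{proposition}

\begin{proof}
The manifold $M_0$ is the union of a $\Sigma$-bundle over $B$ and a bundle over $\partial B$ with fibre
\[
N=\Sigma\times[-1,1]\big/\big((x,v)\sim(rx,-v)\big).
\]
This is an interval bundle over the bounded surface $\Sigma/r$, so it is a handlebody. Its meridians are the curves $\beta_1,\alpha_2$, which $r$ reverses. The handlebody $N'=gN$ has meridians $\beta_2,\alpha_1$. Thus $N\cup_\Sigma N'=S^3$. The map $f$ preserves both systems of meridians up to isotopy, so it extends over $N$ and $N'$.

\underline{Step 1: $H_1(M)=0$.}
Sweeping $\beta_2$ over a parallel of $a$ gives a torus that meets $L_2$ once and misses $L_1$. Sweeping $\beta_1$ twice over a parallel of $b$ gives a torus that meets $L_1$ once and misses $L_2$. So $\mu_1,\mu_2$ are null-homologous in the complement of $L_1\cup L_2$, and
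\[
H_1(M)=H_1(M_0)/\langle\lambda_1,\lambda_2\rangle .
\]
The homology of the fibre dies in $M_0$, since $\beta_1$ and $\alpha_2$ bound and $g$ exchanges the handles. Finally, $\lambda_1,\lambda_2$ project to $a,b$.

\underline{Step 2: a simpler manifold.}
Let $J\subset B$ be a proper arc that misses $a$ and crosses $b$ once. Cutting $B$ along $J$ gives an annulus with core $a$. The two arcs of $\partial B\setminus J$ lie on different boundary circles of this annulus. Crossing $J$ applies $g$, so one arc carries $N$ and the other carries $N'$. In particular, the hypersurface of $M_0$ over $J$ is the double $DN$. It misses $L_1$ and meets $L_2$ in $\delta$.

Cut $M_0$ along $DN$ and fill both boundary components with $N\times I$. The result $M_1$ is the mapping torus of a diffeomorphism of $N\cup\Sigma\times I\cup N'=S^3$ that extends $f^j$. This diffeomorphism is the identity near the unknot $\alpha_2$.

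A diffeomorphism of a solid torus that fixes the boundary is isotopic to the identity. So the exterior of $L_1$ in $M_1$ is $T^2\times D^2$, and its meridian is the longitude of $\alpha_2$. That curve and $\mu_1+\lambda_1$ form part of a basis of $H_1(T^3)$. Hence the surgery on $L_1$ turns $M_1$ into $S^1\times S^3$.

\underline{Step 3: the second surgery.}
In $DN$, the double of the disc bounded by $\alpha_2$ is a sphere that misses $L_1\cup L_2$. Let $M_0'$ and $M'$ be the results of surgery on this sphere in $M_0$ and $M$. The hypersurface $DN$ is compressed to $Y=S^1\times S^2$. Since $\delta$ meets $\beta_1$ once, it is isotopic in $Y$ to $S^1\times\{\mathrm{pt}\}$. Cutting $M_0'$ along $Y$ and filling with two copies of $S^1\times B^3$ gives $M_1$.

Let $P$ be a regular neighbourhood of $Y\cup L_2$ in $M_0'$. In $M_1$, the two copies of $S^1\times B^3$ are joined along their generating circles by the annulus $L_2\setminus\delta$. A neighbourhood of this union is again $S^1\times B^3$, and its complement is $M_0'\setminus P$.

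On the other hand, $P$ is the union of $\nu L_2$ and $(Y\setminus\nu\delta)\times I$, attached along $\partial\nu\delta\times I$. The curve $\mu_2+\lambda_2$ crosses the torus $\partial\nu\delta$ once. After the surgery, that torus is therefore $T^2\times\{\mathrm{pt}\}$ in the boundary of the new $T^2\times D^2$. So the surgery turns $P$ into $(Y\setminus\nu\delta)\times I$ with a collar attached, which is $S^1\times B^3$.

Together with Step 2, this shows that $M'$ is obtained from $S^1\times S^3$ by removing a copy of $S^1\times B^3$ and gluing it back. Every diffeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$ \cite{LaP}, so $M'\cong S^1\times S^3$. Now $M$ is obtained from $M'$ by surgery on a circle. By Step 1 this circle generates $\pi_1(M')$, so $M\cong S^4$.
\end{proof}

\subsubsection{The representation}
Collapsing $C$ to a point gives a $\Gamma$-equivariant map from $\Sigma$ to a wedge of two tori. It induces a homomorphism from the orbifold group of $M_0$ onto $(\Z^2*\Z^2)\rtimes\Gamma$. Map the latter group to $\mathfrak S_5$ by
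\begin{gather*}
\alpha_1\mapsto(14)(23),\quad\beta_1\mapsto(12)(34),\quad
\alpha_2\mapsto(12)(35),\quad\beta_2\mapsto(15)(23),\\
a\mapsto1,\qquad b\mapsto(13)(45),\qquad\rho\mapsto(12).
\end{gather*}
This is well defined. The two handles map onto the Klein four-groups of $\{1,2,3,4\}$ and $\{1,2,3,5\}$, so $f$ acts trivially on the images. Conjugation by $(13)(45)$ exchanges the images of $\alpha_1,\alpha_2$ and those of $\beta_1,\beta_2$. Conjugation by $(12)$ acts as in \eqref{reflections}.

Call the composite $\Phi$. It takes a meridian of $G_j$ to $(12)$. It kills $\mu_1$, $\mu_2$ and $\lambda_1$. The element $\Phi(b')=\Phi(\alpha_1b)$ is a $5$-cycle, and $\Phi(\delta)=\Phi(\alpha_1\alpha_2)=\Phi(b')^2$. So it also kills $\lambda_2$. Hence $\Phi$ induces a homomorphism on $\pi_1(M\setminus G_j)$.

The surface $\Sigma\setminus\delta$ consists of two annuli joined by two strips. The image of its fundamental group in $\Z^2*\Z^2$ contains $\alpha_1$, $\alpha_2$ and an element $\beta_1^{\pm1}\beta_2^{\pm1}$. Its image in $\mathfrak S_5$ thus contains the $5$-cycle $\Phi(\alpha_1\alpha_2)$ and the $3$-cycle $\Phi(\alpha_1\beta_1\beta_2\alpha_2)=(24)(25)$. Therefore
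\begin{equation}\label{onto}
\Phi(\pi_1(\Sigma\setminus\delta))\ \text{is the alternating group.}
\end{equation}
In particular $\Phi$ is onto.

The branched cover $X$ associated with $\Omega\times\{\pm1\}$ is a $10$-fold unbranched cover of the double branched cover of $M$. So it has $\chi=40$ and $\sigma=0$, and a symplectic form which $\iota$ reverses. The next proposition completes the proof of Theorem~\ref{blocks}.

\subsubsection{The first Betti number}

\begin{proposition}\label{betti}
We have $b_1(X)=0$.
\end{proposition}

\begin{proof}
Let $X_0$ be the corresponding cover of $M_0$. It is a bundle over $DB$ whose fibre $\widetilde\Sigma$ is a connected $10$-fold cover of $\Sigma$. We obtain $X$ from $X_0$ by surgeries on the components of the preimage of $L_1\cup L_2$. These lie over $a$, $b$ and their mirror images. Each surgery kills a curve that maps homeomorphically to $\mu_i+\lambda_i$.

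Let $\tilde f,\tilde g,\tilde g'$ be the monodromies of $X_0$ along $a$, $b$ and $\rho b\rho$. They cover $f^j$, $g$ and $rgr$. The last two are involutions, and $\tilde f$ is the identity over $T_2$.

Let $\Theta$ be the graph whose vertices are the components of the preimage of $T_1\sqcup T_2$ and whose edges are the lifts of $C$. Its edges are indexed by $\Omega$, and its vertices by the orbits of the two Klein four-groups. Consider the filtration
\[
\cH_0\subset\cH_1\subset\cH=H_1(\widetilde\Sigma;\Q).
\]
Here $\cH_0$ is spanned by the cores of the lifts of $C$, and $\cH_1$ by the cycles lying over $T_1\sqcup T_2$. Then $\cH/\cH_1=H_1(\Theta;\Q)$, and the intersection form makes $\cH_0$ dual to it. The quotient $\cH_1/\cH_0$ is the homology of the tori obtained by capping off the vertex surfaces.

\underline{Claim.} \emph{No non-zero vector of $\cH/\cH_1$, $\cH_1/\cH_0$ or $\cH_0$ is fixed by both $\tilde g$ and $\tilde g'$.}

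On $\Theta$, these maps exchange the two kinds of vertices and act on edges by $(13)(45)$ and $(23)(45)$. Their product acts by a $3$-cycle of $\{1,2,3\}$. The quotient of $\Theta$ by that product is a square, whose consecutive edges are the orbits of $\{1,2\}$, $\{1,4\}$, $\{4,5\}$ and $\{1,5\}$. The map $\tilde g$ reflects this square. This proves the claim for $\cH/\cH_1$. The action on $\Theta$ is through a finite group, so the claim also holds for the dual space $\cH_0$.

For the middle quotient, note that $\tilde g\tilde g'$ covers $grgr$, which acts on each $H_1(T_i)$ with trace $-3$. The rational homology of a capped vertex surface maps isomorphically to that of the corresponding $T_i$. So a power of $\tilde g\tilde g'$ acts on $\cH_1/\cH_0$ by a direct sum of hyperbolic matrices. This proves the claim.

Now let $\xi\in H^1(X;\Q)$, and restrict it to the complement of the surgery tori. The complement of the four curves in $DB$ is connected, and the fibres over it miss the tori. Write the restriction of $\xi$ to such a fibre, near the base point, as $\zeta\mapsto\zeta\cdot v$ with $v\in\cH$. Sweeping a cycle $\zeta$ over parallels of $a$ and $b$, and counting its intersections with the tori, gives
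\begin{equation}\label{sweep}
\tilde f^{-1}v-v=D_2,\qquad\tilde gv-v=D_1 .
\end{equation}
Here $D_1$ is a combination of the lifts of $\alpha_2$, and $D_2$ is a combination of the lifts of $\delta$. Up to an overall sign, the coefficient of each lift is the value of $\xi$ on the meridian of the torus containing it. Corresponding equations hold over the mirror half of $DB$, and each deduction below applies to both halves.

\underline{Step 1: $v\in\cH_0$.}
Since $D_1\in\cH_1$, the class of $v$ in $\cH/\cH_1$ is fixed by $\tilde g$, and likewise by $\tilde g'$. So $v\in\cH_1$. Next, \eqref{sweep} gives $\tilde gD_1=-D_1$. But $D_1$ lies over $T_2$ and $\tilde gD_1$ lies over $T_1$. Hence
\begin{equation}\label{Dzero}
D_1\in\cH_0 .
\end{equation}
So the class of $v$ in $\cH_1/\cH_0$ is fixed by $\tilde g$ and $\tilde g'$, and $v\in\cH_0$.

\underline{Step 2: $\xi$ vanishes on the lifts of $\mu_2$.}
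The map $\tilde f$ fixes $\cH_0$, so $D_2=0$. By \eqref{onto}, the lifts of $\delta$ have connected complement in $\widetilde\Sigma$. They are thus linearly independent, and all the coefficients of $D_2$ vanish.

\underline{Step 3: $\xi$ vanishes on the lifts of $\mu_1$.}
By Step 2, $\xi$ extends over the whole mapping torus above a parallel of $a$. Each point $x\in\widetilde\Sigma$ over $T_2$ sweeps out a loop $a_x$ there. If $\ell$ is a path from $x$ to another such point $x'$, then $a_x-a_{x'}$ is homologous to $\pm(\tilde f\ell-\ell)$. This cycle lies in $\cH_1$, because $\tilde f$ acts trivially on $\Theta$. It therefore pairs trivially with $v\in\cH_0$.

So $\xi$ takes the same value on all lifts of $\lambda_1$. By the surgery relations, it takes the same value on all lifts of $\mu_1$. Thus $D_1$ is a multiple of the full preimage of $\alpha_2$. That preimage is non-zero in $\cH_1/\cH_0$, so the multiple is zero by \eqref{Dzero}.

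\underline{Step 4.}
Now $\xi$ extends to $X_0$, and $v\in\cH_0$ is fixed by $\tilde g$ and $\tilde g'$. Hence $v=0$, and $\xi$ is pulled back from $DB$. It vanishes on the lifts of $\lambda_1$ and $\lambda_2$, which project to a basis of $H_1(DB)$. So $\xi=0$.
\end{proof}

We record what this gives for the Seiberg--Witten invariants. We have $b^+(X)=19$. The fixed set of $\iota$ consists of Lagrangian tori and Klein bottles, so both its Euler characteristic and its self-intersection vanish. The Lefschetz and $G$-signature formulas then show that $\iota^*$ has trace $-1$ on $H^+(X)$.

Choose a compatible almost complex structure which $\iota$ reverses. Pull-back by $\iota$ followed by conjugation makes the canonical spin$^c$ structure $\s_\omega$ Real. Since $c_1^2=2\chi+3\sigma=80$, we obtain
\begin{equation}\label{numbers}
b_1=0,\qquad b^+=19,\qquad b^+_-=d(\s_\omega)=10,\qquad SW(X,\s_\omega)=\pm1 .
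\end{equation}
The last equality is Taubes's theorem \cite{Tau}.

\subsection{Proof of Theorem~\ref{main}}
By taking mirror images we may assume that $e\ge0$. By Lemma~\ref{top}, it suffices to verify the hypotheses of Proposition~\ref{criterion} for one surface $F$ of each type. Let $P_+$ be the standard projective plane with $e=2$. Its double branched cover is $\overline{\C P^2}$.

\subsubsection{The case $e=2h$}
This is the situation of \cite{Miy}. Take $F=\#_hP_+$, let $V$ be its exterior, and let $q$ be a meridian. Use the double cover. Then $X_n=\#_h\overline{\C P^2}\#\Sigma_2(nS)$. It has a Real spin$^c$ structure with $d=0$, whose degree is odd by Lemma~\ref{parity}(1).

\subsubsection{The sphere}\label{sphere}
Let $K_0$ be the $3$-twist spun trefoil. By Zeeman \cite{Zee}, $E(K_0)$ fibres over the circle, with fibre the punctured manifold $S^3/Q_8$ and monodromy of order three. Its group is $\Pi=Q_8\rtimes\langle m\rangle$, where $m$ is a meridian and $m^3$ is central. Let $V$ be a thickened fibre, let $q\subset V$ be a loop of order four, and put $K_n=K_0(q,nS)$.

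The subgroup $\Pi_1=\langle q\rangle\times\langle m^3\rangle$ has index $6$. Define $\phi\colon\Pi_1\to\Z/4$ by $\phi(q)=\phi(m^3)=1$, and let $\Pi_2$ be the kernel of $\phi$ modulo $2$. Put
\[
\Delta=\Pi/\Pi_2,
\]
with $\iota$ given by multiplication by $m^3$. This is a Real cover with $12$ sheets. The meridian has two orbits, each of length six and invariant under $\iota$. The loop $q$ has the orbit $\{\Pi_2,m^3\Pi_2\}$, so hypothesis (1) holds.

Let $Z_n$ be the associated unbranched cover of $\widehat E(K_n)$. By the proof of Lemma~\ref{top}, it is equivariantly homeomorphic to $Z_0$, which is an $\R P^3$-bundle over the circle. So $Z_n$ has the rational cohomology of $S^1\times S^3$, and $\iota$ acts trivially on it.

The quotient $Z_n/\iota$ is spin, since it covers a homology $S^1\times S^3$. Pull back a spin structure, and twist it by the real line bundle defined by $\phi\colon\Pi_2\to2\Z/4\Z$. The involution lifts to this line bundle with square $-1$, so we obtain a Real spin structure on $Z_n$. Its degree is odd by Lemma~\ref{parity}(1).

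The branched cover $X_n$ of $K_n$ is obtained from $Z_n$ by replacing two caps $S^1\times B^3$ by caps $D^2\times S^2$. By Proposition~\ref{gluing}, it has $b_{1,-}=0$ and the same odd degree. So hypothesis (2) holds for $F=K_0$.

\subsubsection{The remaining cases}
Every remaining type with $e\ge0$ is realized by
\[
F'=\#_kG_j\ \#\ \#_lP_+,\qquad k\ge1,\quad l\ge0.
\]
For an orientable surface, take $j=2$ and $l=0$, with $k$ the genus. For a non-orientable surface, take $j=1$, $l=e/2$ and $k=(h-l)/2$.

Map the group of $F'$ onto $\mathfrak S_5$, using $\Phi$ on each copy of $G_j$ and sending the meridian of each $P_+$ to $(12)$. Choose a loop $w$ in the complement of the first copy of $G_j$ with $\Phi(w)=(123)(45)$. Put
\[
F=F'(w,K_0),
\]
and take $V$ and $q$ inside $E(K_0)$ as in \S\ref{sphere}. Then $F_n=F'(w,K_n)$.

\underline{The cover.}
The orbits of $w$ on $\Omega$ have lengths $1$, $3$ and $6$, and $\Phi(w)$ is odd. So on $\Omega\times\{\pm1\}$ the loop $w$ has:
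\begin{enumerate}
\item[(i)] one orbit of length $2$, on which $\iota=w$;
\item[(ii)] one orbit of length $6$, on which $\iota=w^3$;
\item[(iii)] two orbits of length $6$, exchanged by $\iota$.
\end{enumerate}
Take two copies of $\Omega\times\{\pm1\}$, and extend the action to the group of $F$ as follows. Identify the union of the two orbits of type (ii) with $\Delta$, so that $w$ corresponds to $m$, and let $\Pi$ act accordingly. On the other orbits let $\Pi$ act through its abelianization. This action commutes with $\iota$. It is transitive, since $\Delta$ joins the two copies. We obtain a Real cover of $F$ with $40$ sheets. It satisfies hypothesis (1), because $\Delta$ does.

\underline{The surgeries.}
Each connected sum sphere between two copies of $G_j$ has ten lifts in each copy of the $20$-fold cover. They correspond to the orbits of the meridian, and $\iota$ permutes them as $(12)$ permutes $\Omega$. Thus four of them are necks of type (a), and the other six are exchanged in pairs.

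Cut $X_n$ along all the exchanged spheres and cap with balls. The result $X_n'$ is connected, since the invariant spheres remain. We recover $X_n$ from $X_n'$ by pairs of $0$-surgeries exchanged by $\iota$. For each pair, join the feet of one $0$-surgery by an arc in general position, and use its image under $\iota$ for the other. Surgery on the two resulting circles cancels the pair. Hence $X_n'$ is obtained from $X_n$ by equivariant surgeries.

\underline{The degree.}
Cut $X_n'$ along the invariant spheres just described. Cut it also along the lifts of $\partial\nu w$ of types (i) and (ii), which are necks of type (b). Cap with $B^4$ and $S^1\times B^3$. The components are:
\begin{itemize}
\item the manifold $Z_n$;
\item two copies of the double cover of $\widehat E(K_n)$;
\item $2k-2$ copies of the manifold $X$ of Theorem~\ref{blocks};
\item two copies of a manifold $X^*$.
\end{itemize}
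Here we have attached all the summands $P_+$ to the first copy of $G_j$. So $X^*$ is obtained from $X\#10l\,\overline{\C P^2}$ by replacing neighbourhoods of the two circles of type (iii) by copies of the $6$-fold cyclic cover $R$ of $E(K_n)$.

We saw that $Z_n$ has $b_{1,-}=0$ and a Real spin structure of odd degree. The same argument applies to the double cover of $\widehat E(K_n)$, with $\phi$ the linking number modulo $4$. The manifold $X$ has non-zero degree by \eqref{numbers} and Lemma~\ref{parity}(2).

It remains to treat $X^*$. The involution acts on each summand $\overline{\C P^2}$ by complex conjugation, or exchanges it with another summand. So $\s_\omega$ extends to a Real spin$^c$ structure with $c_1=\pm1$ on each exceptional sphere. Extend it further by any spin$^c$ structure on one copy of $R$ and its conjugate on the other.

The manifold $R$ is homeomorphic to a bundle over the circle whose fibre is a punctured rational homology sphere. So it satisfies the hypotheses of Lemma~\ref{circle}. By that lemma and the blow-up formula, all the equalities \eqref{numbers} hold for $X^*$. Its degree is non-zero by Lemma~\ref{parity}(2).

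By Proposition~\ref{gluing}, $X_n'$ has $b_{1,-}=0$ and a Real spin$^c$ structure of non-zero degree. This is hypothesis (2), and Theorem~\ref{main} follows. \qed

\end{document}
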